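\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\near}{\one_{\mathrm{near}}}
\newcommand{\far}{\one_{\mathrm{far}}}
\DeclareMathOperator{\dv}{div}

\title[Contraction of Planar Viscous Shocks]{$L^2$-type Contraction of Planar Viscous Shocks for Systems of Conservation Laws and the Compressible Navier--Stokes Equations}
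\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that weak extremal shocks of a general class of hyperbolic--parabolic systems are stable in relative entropy, up to a shift, under perturbations of any size. The domain is $\R$, $\R\times\mathbb T$ or $\R\times\mathbb T^2$. The admissible strength of the shock does not depend on the perturbation, and on $\R$ the estimate is uniform in the viscosity. The result also holds for the barotropic Navier--Stokes equations with constant viscosities, vacuum and unbounded density, with $\gamma>1$ in 2D and $\gamma>3$ in 3D. For these equations we construct global weak solutions that obey the estimate. The proof corrects a weighted relative entropy by a term which detects concentration of the density.
\end{abstract}

\maketitle

Our subject is the $n\times n$ system of viscous conservation laws
\begin{equation}\label{eq:main}
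\del_tU+\sum_{j=1}^d\del_jf_j(U)=\nu\sum_{j,k=1}^d\del_j\big(B_{jk}(U)\,\del_k\eta'(U)\big)
\end{equation}
on $\Omega=\R\times(\R/L\mathbb Z)^{d-1}$, where $d\in\{1,2,3\}$. The measure on $\Omega$ is normalized so that a cross-section has measure one. The unknown takes values in a convex set $\mathcal V\subset\R^n$, and $\eta$ is a convex entropy. We write $f=f_1$, we let $Q$ be the entropy flux in the direction $x_1$, and for any function $g$ we put
\[ g(U|V)=g(U)-g(V)-g'(V)(U-V),\qquad Q(U;V)=Q(U)-Q(V)-\eta'(V)\cdot(f(U)-f(V)). \]

Fix an interior state $U_-$ near which the coefficients are smooth and $\eta''>0$. Fix also a finite exponent $q\geq6$, with $q=6$ if $d=3$. We use the following conditions, in which $\Lambda$ is a constant and $U$ ranges over $\mathcal V$.
\begin{enumerate}[label=(A\arabic*)]
\item For an orthogonal projection $\Pi$ we have $B_{jk}=\Pi B_{jk}\Pi$, $|B_{jk}|\le\Lambda$, and $\sum\zeta_j\cdot B_{jk}\zeta_k\ge\Lambda^{-1}\sum|\Pi\zeta_j|^2$ for all $\zeta_j\in\R^n$.
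\item The smallest eigenvalue $\lambda$ of $f'(U_-)$ is simple. Its eigenvector $r$ and the vector $l=\eta''(U_-)r$ satisfy $\Gamma:=\nabla\lambda\cdot r>0$ and $\Pi l\neq0$. We normalize $l\cdot r=2$.
\item $|f_j(U)|\le\Lambda(1+\eta(U|U_-))$.
\item $Q(U;U_-)-\lambda\eta(U|U_-)\ge\Lambda^{-1}\eta(U|U_-)-\Lambda|\Pi(\eta'(U)-\eta'(U_-))|^2(1+\eta(U|U_-))^{1-2/q}$.
\end{enumerate}
When the dissipation is nondegenerate ($\Pi=I$), conditions (A3) and (A4) hold whenever $\eta''$, its inverse and the $f_j''$ are bounded. For $n=d=1$ and $B=1$ this is the setting of Stokols \cite{St}. When $\Pi\ne I$, condition (A4) says that disturbances which escape the dissipation carry their entropy faster than the shock.

Our second subject is the barotropic Navier--Stokes system
\begin{equation}\label{eq:NS}
\del_t\rho+\dv(\rho u)=0,\qquad \del_t(\rho u)+\dv(\rho u\otimes u)+\nabla p(\rho)=\nu(\mu\Delta u+\mu'\nabla\dv u),
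\end{equation}
with constants $\mu>0$, $\mu'\ge0$. The state $U_-$ has density $1$ and velocity parallel to $e_1$. We assume $p\in C^1[0,\infty)\cap C^\infty(0,\infty)$, $p(0)=0$, $p'>0$ on $(0,\infty)$, $(\rho p)''(1)\ne0$, and
\begin{equation}\label{eq:p}
\lim_{\rho\to\infty}\rho^{1-\gamma}p'(\rho)\in(0,\infty),\qquad \gamma>1\ \text{ if }d\le2,\qquad\gamma>3\ \text{ if }d=3 .
\end{equation}
In this case $q$ is chosen so that $4/q+1/\gamma<1$. The system has the form \eqref{eq:main} with
\[ U=(\rho,\rho u),\qquad \eta=\tfrac12\rho|u|^2+H(\rho),\qquad H(\rho)=\rho\int_1^\rho z^{-2}p(z)\,dz,\qquad \Pi\eta'(U)=(0,u). \]
On the vacuum set the last formula is a definition. Conditions (A1)--(A3) hold, but (A4) fails at large densities.

For small $\eps>0$ there is a Lax shock $(U_-,U_+)$ of the first family with $l\cdot(U_--U_+)=2\eps$ and speed $\sigma=\lambda+O(\eps)$. It has a small viscous profile $S(x_1-\sigma t)$ solving \eqref{eq:main}; see Lemma~\ref{lem:profile}. Shocks of the last family are obtained by reflection.

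A \emph{weak solution} solves \eqref{eq:main} with datum $U_0$ in distributions, and satisfies $\eta(U|S)\in L^\infty_tL^1_x$ and $\Pi(\eta'(U)-\eta'(S))\in L^2_tH^1_x$ on each compact interval $[0,T]$ of its lifespan. For \eqref{eq:NS} we include the usual properties of the solutions of Lions and Feireisl: the continuity equation holds in the renormalized sense, $\rho\in C([0,T];L^1_{loc})$, and
\begin{equation}\label{eq:lions}
\sup_{k\in\R}\int_0^T\!\!\int_{|x_1-k|<1}\rho^{\gamma(1+2/q)}\,dx\,dt<\infty .
\end{equation}
A weak solution is an \emph{entropy solution} if $\int_0^T\!\int_{|x_1|<M}|Q(U;S)|=o(M)$ as $M\to\infty$, and if for all test functions $\chi(t,x_1)\ge0$
\begin{equation}\label{eq:entropy}
\iint\eta(U)\del_t\chi+Q(U)\del_1\chi-\nu B(U)\nabla\eta'(U):\nabla\big(\chi\Pi\eta'(U)\big)\,dx\,dt+\int\chi(0,\cdot)\,\eta(U_0)\,dx\ge0 .
\end{equation}
Here $B\zeta:\zeta'=\sum\zeta_j'\cdot B_{jk}\zeta_k$. Smooth solutions satisfy \eqref{eq:entropy} with equality.

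\begin{theorem}[Main Theorem]\label{thm:main}
Assume either \textup{(A1)--(A4)}, or that the system is \eqref{eq:NS} with a pressure as above. There are constants $\eps_0,C>0$, independent of $\nu$ and $L$, with the following property.

Let $\nu>0$ and $0<\eps\le\eps_0$. If $d\ge2$, assume $\eps L\le\eps_0\nu$. Let $U$ be any entropy solution with $E_0:=\int\eta(U_0|S)\,dx<\infty$. Then there is a Lipschitz function $X$ such that for almost every $t$
\[ \int\eta\big(U(t,x)\,\big|\,S(x_1-\sigma t-X(t))\big)\,dx\le CE_0,\qquad
|X(t)|\le C\Big(\frac{\sqrt{(t+\nu/\eps)E_0}}{\eps}+\frac{E_0}{\eps^2}\Big). \]
\end{theorem}

Neither $\eps_0$ nor $C$ depends on $E_0$. Thus, for a given viscosity and a given torus, each sufficiently weak shock is stable against all perturbations at once. This is also what an inviscid limit requires, since rescaling to $\nu=1$ multiplies $E_0$ by $1/\nu$. If $\hat S$ is the inviscid shock, the theorem and \eqref{eq:triangle} below give
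\[ \int\eta\big(U(t)\,|\,\hat S(\cdot-\sigma t-X(t))\big)\,dx\le C\int\eta(U_0|\hat S)\,dx+C\eps\nu . \]
For $d=1$, the shock $\hat S$ is therefore stable and unique among vanishing viscosity limits, for every viscosity allowed above. For $d\geq2$ the same holds in thin channels. We obtain no inviscid limit at fixed $L$.

Theorem~\ref{thm:main} is a consequence of a contraction property.

\begin{theorem}\label{thm:technical}
Under the hypotheses of Theorem~\ref{thm:main} there is a functional $\F(U,\xi)$, with
\[ \Big|\F(U,\xi)-\int\eta(U|S(x_1-\xi))\,dx\Big|\le C\eps\int\eta(U|S(x_1-\xi))\,dx, \]
such that $\cM(t):=\min_\xi\F(U(t),\sigma t+\xi)$ is non-increasing along every entropy solution. More precisely, for all $t_1<t_2$ in a set of full measure containing $0$,
\[ \cM(t_2)+\frac1C\int_{t_1}^{t_2}\!\!\int\nu\,\big|\nabla\Pi(\eta'(U)-\eta'(S))\big|^2+|S'|\,\eta(U|S)\,dx\,dt\le\cM(t_1). \]
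Here $S$ is evaluated at $x_1-\sigma t-\xi(t)$, and $\xi(t)$ is a measurable choice of minimizer.
\end{theorem}

In particular a global solution approaches the shifted profile, in time average, on every bounded neighborhood of the shock. For the Navier--Stokes equations there are global solutions to which this applies.

\begin{theorem}\label{thm:existence}
Consider \eqref{eq:NS} with $d\in\{2,3\}$, and let $\eps,\nu,L$ be as in Theorem~\ref{thm:main}. For every datum with $E_0<\infty$ there is a global weak solution satisfying the conclusions of Theorems~\ref{thm:main} and~\ref{thm:technical}.
\end{theorem}

The relative entropy method is due to Dafermos \cite{Da} and DiPerna \cite{Di}. Its weighted and shifted version for viscous shocks, including the nonlinear Poincar\'e inequality on which we rely, is due to Kang and Vasseur \cite{KV2,KV3}. They treated the 1D Navier--Stokes equations with density-dependent viscosity by means of an effective velocity. Kang \cite{Ka} and Stokols \cite{St} treated scalar equations, and we follow \cite{St} in writing the dissipation and the perturbation in terms of $\eta'(U)$. Contraction for large perturbations has since been proved for other particular 1D systems, for example in \cite{CKKV,EKK}. For general 1D systems, Kwon, Meng and Vasseur \cite{KMV} use the method in the perturbative setting of time-asymptotic stability. To our knowledge Theorem~\ref{thm:main} is new for general systems even when $d=1$. Weighted contraction can fail for intermediate families \cite{KV1} and, with weights of the present kind, for strong shocks \cite{BC}.

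In several dimensions, contraction was known for scalar equations \cite{KVW,KO}. For \eqref{eq:NS} on $\R\times\mathbb T^2$, Wang and Wang \cite{WW} proved stability of weak shocks under perturbations small in $H^2$. Chen, Cheng, Vasseur and Wang \cite{CCVW} obtained an inviscid limit at fixed $L$ for density-dependent viscosities. Their perturbations may be large, but the non-planar part must be exponentially small in $1/\nu$. Here the non-planar part is arbitrary.

Three points are specific to our proof. First, the oscillation of the weight is a large fixed multiple of $\eps$. All estimates then live on the scale of the shock layer, and Sobolev's inequality can replace the pointwise bounds used in 1D. Second, as in the orbital stability of solitary waves, the shift is a minimizer rather than the solution of an ODE. Third, for \eqref{eq:NS}, dense fluid moving upstream produces a flux that neither the weight nor the viscosity controls. We absorb it by adding to the functional a weighted form of the multiplier in Lions' pressure estimate \cite{Li}. Related corrections have been used to prove decay to constant states \cite{FZZ}.

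Section~\ref{sec:time} differentiates the weighted relative entropy, and Section~\ref{sec:lemmas} collects the tools for estimating the result. Section~\ref{sec:functional} shows that the derivative is negative at critical shifts. Theorems~\ref{thm:main} and~\ref{thm:technical} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:existence} in Section~\ref{sec:existence}.

\section{Time derivative}\label{sec:time}

Since $\eta''f'$ is symmetric, (A2) shows that
\[ A:=(f'(U_-)-\lambda)\,\eta''(U_-)^{-1} \]
is symmetric and non-negative with kernel $\R l$. Also $l$ is a left eigenvector, and $l\cdot f''(U_-)(r,r)=2\Gamma$. Let $B_0$ be the symmetric part of $B_{11}(U_-)$, and let $\beta=l\cdot B_0l>0$.

We pass to the frame of the shock, which replaces $f$ by $f_\sigma(U)=f(U)-\sigma U$. Our statements are invariant under dilations of $(t,x)$, so we may assume
\[ \nu=\Gamma\eps/\beta . \]
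We denote the new period by $\ell$. In the original variables, $\ell=\Gamma\eps L/(\beta\nu)$. If $d=1$ we set $\ell=0$.

\begin{lemma}[Profile]\label{lem:profile}
For small $\eps$ there is a profile $S=U_-+O(\eps)$ along which $y:=l\cdot(U_--S)/(2\eps)$ increases from $0$ to $1$. With $\phi:=y'$ we have
\[ \phi=(1+O(\eps))\,y(1-y),\qquad|\phi'|\le2\phi,\qquad \eta'(S)'=-\eps\phi\,l_\eps,\qquad |f_\sigma(S)'|\le C\eps^2\phi, \]
where $l_\eps(x_1)=l+O(\eps)$.
\end{lemma}

\begin{proof}
We recall the reduction of Majda and Pego \cite{MP,Pe}. The equation is $\nu B_{11}(S)\eta'(S)'=f_\sigma(S)-f_\sigma(U_-)$. In the variable $\eta'(S)$, the linearization of the right side at $(S,\sigma)=(U_-,\lambda)$ is $A$. Since $\Pi l\ne0$, this is positive definite on $\ker\Pi$, so the algebraic part of the equation determines $(I-\Pi)\eta'(S)$.

What remains is an ODE for $\Pi\eta'(S)$ in the variable $x_1/\nu$. Its linearization is $B_{11}^{-1}\hat A$, where $\hat A\ge0$ is a Schur complement of $A$ with kernel $\R\Pi l$. Because $B_{11}$ is coercive on the range of $\Pi$, the only eigenvalue on the imaginary axis is $0$, and it is algebraically simple. The center manifold theorem, with parameter $\sigma$, gives invariant curves through $U_\pm$ with uniformly bounded $C^3$ norms. In the parameter $\tau=l\cdot(S-U_-)/2\in[-\eps,0]$, their tangent is $r+O(\eps)$.

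Multiplying the equation by $l$ gives $\nu(\beta+O(\eps))\tau'=k(\tau)$, where $k(0)=k(-\eps)=0$ and $k''=2\Gamma+O(\eps)$. Thus $y=-\tau/\eps$ solves $y'=\Phi(y)$ with $\Phi=(1+O(\eps))y(1-y)$ and $|\Phi'|\le1+O(\eps)$. The remaining claims follow from $S'=-\eps\phi\,(r+O(\eps))$.
\end{proof}

In the estimates we center the profile so that $y(0)=1/2$. Then
\begin{equation}\label{eq:tails}
\phi(z)\le Ce^{-|z-x_1|/2}\phi(x_1)\quad\text{whenever $x_1$ lies between $0$ and $z$}.
\end{equation}
The measure $\phi\,dx$ is a probability measure on $\Omega$. We write $\av{g}=\int\phi g\,dx$ and $\norm{g}_m=\av{|g|^m}^{1/m}$. Unweighted norms are written $\norm{g}_{L^m}$, and $\bar g(x_1)$ is the mean of $g$ over a cross-section.

Let $K$ be a large constant, to be fixed in Section~\ref{sec:proof}. We assume and define
\begin{equation}\label{eq:regime}
\eps\le K^{-2},\qquad\ell\le K^{-1},\qquad a:=1-K\eps y .
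\end{equation}
Until $K$ is fixed, the constants $c,C>0$ are independent of $K,\eps,\ell$ and $U$. The symbol $o(1)$ denotes a quantity tending to $0$ as $K\to\infty$, uniformly in $\eps,\ell$ and $U$. Set
\begin{gather*}
\E=\eta(U|S),\qquad J=Q(U;S)-\sigma\E,\qquad v=\Pi(\eta'(U)-\eta'(S)),\\
E=\int\E\,dx,\qquad N=\av{\E},\qquad D=\int|\nabla v|^2dx,\qquad Z=N+D .
\end{gather*}
These depend on a shift $\xi$, it being understood that $S,\phi,a$ are evaluated at $x_1-\xi$.

Convexity gives $\E\ge c\min(|U-S|,|U-S|^2)$. Using Taylor's theorem when $U$ is close to $S$, and (A1), (A3) otherwise, we find
\begin{equation}\label{eq:elementary}
\begin{gathered}
|U-S|\le C(\E^{1/2}+\E),\qquad |f(U|S)|\le C\E,\qquad|B(U)-B(S)|\le C\E^{1/2},\\
|v-\Pi\eta''(S)(U-S)|\le C(\E+|v|^2).
\end{gathered}
\end{equation}
For states $S_1,S_2$ close to $U_-$ we have $\eta(U|S_2)=\eta(U|S_1)+\eta(S_1|S_2)+(\eta'(S_1)-\eta'(S_2))\cdot(U-S_1)$. Together with the lower bound from convexity, this gives
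\begin{equation}\label{eq:triangle}
\eta(U|S_2)\le C\big(\eta(U|S_1)+|S_1-S_2|^2\big),\qquad|S_1-S_2|^2\le C\big(\eta(U|S_1)+\eta(U|S_2)\big).
\end{equation}

\begin{proposition}[Time Derivative]\label{prop:time}
We have $\del_\xi\int a\E\,dx=\eps Y$. For an entropy solution and each fixed $\xi$,
\begin{equation}\label{eq:time}
\frac d{dt}\int a\E\,dx\le\eps R
\end{equation}
in distributions, with the initial value included. Here
\begin{align*}
Y&=KN-\av{a\,l_\eps\cdot(U-S)},\\
R&=-K\av{J}+\av{a\,l_\eps\cdot f(U|S)}-\cD+R_1,\\
\cD&=\frac\Gamma\beta\int a\,B(U)\nabla v:\nabla v\,dx\ge cD,\qquad |R_1|\le CK\eps\,(Z+\norm{v}_2^2).
\end{align*}
\end{proposition}

\begin{proof}
The formula for $Y$ follows from $\del_\xi a=K\eps\phi$ and $\del_\xi\E=\eta'(S)'\cdot(U-S)$.

Subtract from \eqref{eq:entropy} the equation \eqref{eq:main} tested with $\chi\eta'(S)$. Then subtract the same expression for the solution $S$, which vanishes. This gives
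\[ \iint\E\del_t\chi+J\del_1\chi-\chi\,\eta'(S)'\cdot(f_\sigma(U)-f_\sigma(S))-\nu B(U)\nabla\eta'(U):\nabla(\chi v)+\int(\chi\E)|_{t=0}\ge0 . \]
The symmetry of $\eta''f'$ and the equation for $S$ yield
\begin{align*}
\eta'(S)'\cdot(f_\sigma(U)-f_\sigma(S))&=\eta'(S)'\cdot f(U|S)+f_\sigma(S)'\cdot\Pi\eta''(S)(U-S),\\
\nu\int B(S)\nabla\eta'(S):\nabla(\chi v)&=-\int\chi\,f_\sigma(S)'\cdot v .
\end{align*}
Take $\chi=\omega(t)\,a\,\psi(x_1/M)^2$, where $\psi$ is a cutoff equal to $1$ near $0$, and let $M\to\infty$. The terms containing $\psi'$ tend to zero by the definition of an entropy solution. (Changing $\xi$ changes $J$ by an integrable function.) We obtain \eqref{eq:time} with
\begin{multline*}
\eps R_1=\int a\,f_\sigma(S)'\cdot\big(v-\Pi\eta''(S)(U-S)\big)-\nu\int B(U)\nabla v:(v\otimes\nabla a)\\
-\nu\int(B(U)-B(S))\nabla\eta'(S):\nabla(av).
\end{multline*}
The bound on $R_1$ follows from Lemma~\ref{lem:profile} and \eqref{eq:elementary}.
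\end{proof}

\section{Lemmas}\label{sec:lemmas}

We first isolate the component of the perturbation that belongs to the family of the shock. Define
\[ \alpha=\beta^{-1}\,l\cdot B_0v . \]
Let $h>0$ be a small constant depending only on the system. We call $\{|U-S|\le h\}$ the near set and its complement the far set. On the near set write
\[ \eta'(U)-\eta'(S)=\alpha l+z . \]
Then $z$ lies in the hyperplane $(B_0l)^\perp$, which does not contain $l$. Hence $z\cdot Az\ge c|z|^2$. Define
\[ G=\av{|z|^2\near+\E\far}. \]
Since $\E\ge c$ on the far set, $\av{\far}\le CG\le CN$.

For \eqref{eq:NS}, $u$ will denote the velocity relative to the shock, and $(\tilde\rho,\tilde ue_1)$ the profile. Thus $\tilde u=\sqrt{p'(1)}+O(\eps)$ and $v=u-\tilde ue_1$. Put $\tilde p=p(\rho)-p(\tilde\rho)$ and $\cP=\rho^\gamma|v|\one_{\rho\ge3}$. Under (A4), put $\cP=0$.

\begin{lemma}[Taylor]\label{lem:taylor}
If $h$ is small enough, the following hold. On the near set,
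\begin{enumerate}[label=\textup{(\alph*)}]
\item $J\ge c|z|^2+\frac23\Gamma\alpha^3-C\alpha^4-C\eps\E$,
\item $|\E-\alpha^2|+|l_\eps\cdot f(U|S)-\Gamma\alpha^2|\le C(|z|\E^{1/2}+|\alpha|^3+\eps\E)$,
\item $|l_\eps\cdot(U-S)-2\alpha|\le C(|z|+\eps\E^{1/2}+\E)$.
\end{enumerate}
On the far set,
\begin{enumerate}[label=\textup{(\alph*)},start=4]
\item $J\ge c\E-C|v|^2\E^{1-2/q}-C\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta=\alpha l+z$. On the near set $|\zeta|^2$ is comparable to $\E$, and $U-S=\alpha r+O(|z|+\eps|\zeta|+|\zeta|^2)$. Since $l\cdot r=2$ and $l\cdot f''(r,r)=2\Gamma$, claims (b) and (c) follow.

As a function of $\zeta$,
\[ J=\tfrac12\zeta\cdot A\zeta+\mathcal C(\zeta)+O(\eps|\zeta|^2+|\zeta|^4), \]
where $\mathcal C$ is the cubic part of $J_0(U):=Q(U;U_-)-\lambda\eta(U|U_-)$ in the variable $\eta'(U)-\eta'(U_-)$. The direction $r$ is in the kernel of the Hessian of $J_0$, so $\mathcal C(l)$ can be computed along any curve with tangent $r$. We have
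\[ \frac d{d\tau}J_0(U_-+\tau r)=\big(\eta'(U_-+\tau r)-\eta'(U_-)\big)\cdot\big(f'(U_-+\tau r)-\lambda\big)r=2\Gamma\tau^2+O(\tau^3). \]
Hence $\mathcal C(\zeta)=\frac23\Gamma\alpha^3+O(|z||\zeta|^2)$. Now $\zeta\cdot A\zeta=z\cdot Az\ge c|z|^2$ and $|\zeta|^4\le C\alpha^4+Ch^2|z|^2$. Young's inequality gives (a) for small $h$.

By (A3), $J$ and $\E$ differ from $J_0(U)$ and $\eta(U|U_-)$ by $O(\eps)(1+\E)$. Also $v$ differs from $\Pi(\eta'(U)-\eta'(U_-))$ by $O(\eps)$. As $\E\ge c$ on the far set, (A4) implies (d).

For \eqref{eq:NS} we have instead $J=\tilde u\E+v_1(\E+\tilde p)$. On the far set $1+\rho^\gamma\le C\E$ and $\rho|v|\le C\E^{1/2+1/(2\gamma)}\le C\E^{1-2/q}$. Therefore
\begin{equation}\label{eq:NSflux}
|v_1(\E+\tilde p)|\le C\big(|v|+\rho|v|^3+\cP\big)\le\tfrac12\tilde u\E+C|v|^2\E^{1-2/q}+C\cP,
\end{equation}
which is (d).
\end{proof}

The next lemma is due to Kang and Vasseur \cite[Proposition 3.3]{KV2}. We have dropped a non-negative term from the left side.

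\begin{lemma}[Poincar\'e]\label{lem:KV}
For each $C_1>0$ there is $\delta_0\in(0,1)$ such that every $W\in H^1_{loc}(0,1)$ with $\int_0^1W^2\le C_1$ satisfies
\[ (1+\delta_0)\int_0^1W^2+\frac23\int_0^1W^3\le(1-\delta_0)\int_0^1y(1-y)|W'|^2+\frac1{\delta_0}\Big(\int_0^1W^2+2\int_0^1W\Big)^2, \]
whenever the right side is finite.
\end{lemma}

A function of period $\ell\le1$ in the transverse variables also has a period in $[1,2]$. With our normalization of the measure, Sobolev and Calder\'on--Zygmund constants are therefore independent of $\ell$.

\begin{lemma}[Sobolev]\label{lem:sobolev}
If $0\le\omega\le1$ and $\av\omega\ge1/2$, then every $g\in H^1_{loc}(\Omega)$ satisfies
\[ \norm{g}_q^2+|\bar g(0)|^2\le C\int|\nabla g|^2dx+C\av{\omega|g|^2}. \]
In particular $\norm{v}_q^2+|\bar v(0)|^2\le CZ$ when $N$ is small enough.
\end{lemma}

\begin{proof}
We have $\norm{g-\bar g}_{L^2}\le C\ell\norm{\nabla g}_{L^2}$, and hence $\norm{g-\bar g}_{L^q}\le C\norm{\nabla g}_{L^2}$. Also $|\bar g(x_1)-\bar g(0)|\le|x_1|^{1/2}\norm{\nabla g}_{L^2}$. By \eqref{eq:tails}, $\norm{g-\bar g(0)}_q\le C\norm{\nabla g}_{L^2}$. Finally $\frac12|\bar g(0)|^2\le2\av{\omega|g|^2}+2\norm{g-\bar g(0)}_2^2$. For the last claim take $\omega=\near$.
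\end{proof}

Lemma~\ref{lem:KV} needs the dissipation with its exact coefficient, although $B(U)$ may be far from $B(U_-)$. We recover that coefficient for a coarse approximation of $\alpha$.

\begin{lemma}[Dissipation]\label{lem:dissipation}
Suppose $N\le CK^{-2}$ and $D<\infty$. There is a Lipschitz function $w(x_1)$ with
\[ \norm{\alpha-w}_2^2\le o(1)D,\qquad\norm{w}_q^2+\int|w'|^2\le CZ,\qquad\Gamma\int|w'|^2\le\cD+o(1)D . \]
\end{lemma}

\begin{proof}
Let $M=\lfloor\frac14\log K\rfloor$. Let $w$ be the piecewise linear interpolant of $\bar\alpha$ on the grid of mesh $1/M$ in $[-M,M]$, extended by constants. On each cell $w'$ is the mean of $\bar\alpha'$. Hence
\[ \int w'\bar\alpha'=\int|w'|^2\le CD,\qquad|w'|^2\le CMD . \]
By Poincar\'e's inequality on cross-sections and on cells, and by \eqref{eq:tails}, $\norm{\alpha-w}_2^2\le C(\ell^2+M^{-2})D$. Since $w(0)=\bar\alpha(0)$, the bound on $\norm w_q$ follows as in Lemma~\ref{lem:sobolev}.

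Let $\mathsf b_U$ be the symmetric bilinear form associated with $\zeta\mapsto B(U)\zeta:\zeta$, and let $\Xi=\nabla(wl)$. The form is non-negative, so
\[ \int\mathsf b_U(\nabla v,\nabla v)\ge\int2\mathsf b_U(\nabla v,\Xi)-\mathsf b_U(\Xi,\Xi). \]
Since $\phi\ge ce^{-2M}$ on $[-M,M]$, replacing $\mathsf b_U$ by $\mathsf b_{U_-}$ on the right costs at most
\[ C\norm{w'}_{L^\infty}D^{1/2}\Big(\int_{|x_1|<M}|B(U)-B(U_-)|^2\Big)^{1/2}\le CM^{1/2}e^M(N+\eps^2)^{1/2}D=o(1)D . \]
After the replacement the transverse derivatives integrate to zero. What is left is $2\beta\int w'\bar\alpha'-\beta\int|w'|^2=\beta\int|w'|^2$. As $a\ge1-K\eps$, the lemma follows.
\end{proof}

The last lemma is needed only for \eqref{eq:NS}. For $\int k\,dx=0$ define
\[ \cA k=e_1\int_{-\infty}^{x_1}\bar k+\nabla\Delta^{-1}(k-\bar k), \]
so that $\dv\cA k=k$. For general $k$ define $\cB k=\phi^{-1}\cA[\phi(k-\av k)]$.

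\begin{lemma}[Inverse divergence]\label{lem:bog}
Let $1<s\le m<\infty$ and $1/s-1/m\le1/d$. With constants depending on $m$ and $s$,
\[ \norm{\cB k}_m+\norm{\nabla\cB k}_m\le C\norm k_m,\qquad\norm{\cB k}_m\le C\norm{\phi^{1/m}k}_{L^s},\qquad\norm{\phi^{-1}\cA\dv(\phi g)}_m\le C\norm g_m . \]
\end{lemma}

\begin{proof}
For $0<\varsigma<1$, $1<s<\infty$ and $\int k=0$ we claim that
\[ \norm{\phi^{-\varsigma}\cA k}_{W^{1,s}}\le C\norm{\phi^{-\varsigma}k}_{L^s},\qquad\norm{\phi^{-\varsigma}\cA\dv g}_{L^s}\le C\norm{\phi^{-\varsigma}g}_{L^s}. \]
Consider first the cross-sectional means. For $x_1>0$ write $\int_{-\infty}^{x_1}\bar k=-\int_{x_1}^\infty\bar k$. On each half-line, \eqref{eq:tails} then reduces the estimate to Young's inequality with kernel $e^{-\varsigma|x_1|/2}$. The mean of $\cA\dv g$ is simply $\bar g_1e_1$.

On functions with zero cross-sectional mean, $\nabla\Delta^{-1}$ and $\nabla^2\Delta^{-1}$ are bounded on $L^s$. For a period in $[1,2]$ the transverse frequencies are at least $\pi$, so their kernels are $O(e^{-3|x_1|})$ for $|x_1|\ge1$. Since $\phi(x_1)/\phi(z)\le e^{2|x_1-z|}$, splitting the argument into unit slabs proves the claim.

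Now take $\varsigma=1-1/m$. For the second inequality use also $W^{1,s}\subset L^m$ and $|\av k|\le C\norm{\phi^{1/m}k}_{L^s}$.
\end{proof}

\section{Functional Estimates}\label{sec:functional}

We now show that $R$ is negative when $Y$ is small, apart from the term $\cP$. This estimate concerns a function $U$ of $x$ alone and does not use the equation.

\begin{proposition}[Decrease at critical shifts]\label{prop:core}
Let $K$ be large. If $|Y|\le K^{4/5}(N+\eps N^{1/2})$, then $N\le CK^{-2}$. If in addition $D<\infty$, then
\begin{equation}\label{eq:core}
R\le-cZ-cKG+CK\av\cP .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:elementary}, $KN\le|Y|+C(N^{1/2}+N)$. For large $K$ this gives $N\le CK^{-2}$. Lemma~\ref{lem:sobolev} then yields $\norm v_q^2\le CZ$. Consequently
\begin{equation}\label{eq:errors}
|R_1|\le o(1)Z,\qquad K\av{|v|^2\E^{1-2/q}}\le CKN^{2/3}Z=o(1)Z .
\end{equation}

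We begin with a crude bound. On the near set $\alpha^2\le C\E\le C$, so H\"older's inequality gives
\[ K\av{(|\alpha|^3+\alpha^4)\near}\le CKN^{3/4}\norm v_6^{3/2}\le CN^{1/4}Z^{3/4}. \]
By Lemma~\ref{lem:taylor} (a), (d), together with $\cD\ge cZ-cN$ and $|f(U|S)|\le C\E$,
\[ R\le-cZ-cKG+CN^{1/4}Z^{3/4}+o(1)Z+CK\av\cP . \]
This proves \eqref{eq:core} if $N\le c_1Z$, for a small constant $c_1$ independent of $K$. From now on we may therefore assume
\begin{equation}\label{eq:small}
Z\le CK^{-2}.
\end{equation}

Let $w$ be given by Lemma~\ref{lem:dissipation}. Since $\av\far\le CN$, we have $\norm{\alpha\far}_2\le CN^{1/3}\norm v_6$. Hence $\norm{\alpha\near-w}_2\le o(1)Z^{1/2}$. Both functions are $O(Z^{1/2})$ in $\norm\cdot_4$, so
\[ |\av{\alpha^j\near}-\av{w^j}|\le o(1)Z^{j/2},\qquad j=1,2,3 . \]
We integrate Lemma~\ref{lem:taylor}, using \eqref{eq:elementary} on the far set. With \eqref{eq:errors} and \eqref{eq:small} we obtain
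\begin{align}
K\av J&\ge cKG+\tfrac23\Gamma K\av{w^3}-o(1)Z-CK\av\cP,\label{eq:J}\\
|N-\av{w^2}|+|\av{a\,l_\eps\cdot f(U|S)}-\Gamma\av{w^2}|&\le C\sqrt{GZ}+o(1)Z,\label{eq:N}\\
|\av{a\,l_\eps\cdot(U-S)}-2\av w|&\le C\sqrt G+o(1)\sqrt Z .\label{eq:lin}
\end{align}
The hypothesis on $Y$ gives $|Y|\le o(1)\sqrt Z$. Since $K\sqrt Z\le C$, \eqref{eq:N} and \eqref{eq:lin} imply
\begin{equation}\label{eq:constraint}
\big(K\av{w^2}-2\av w\big)^2\le CG+o(1)Z .
\end{equation}

Regard $W=-Kw$ as a function of $y$, and note that $dy=\phi\,dx_1$. By \eqref{eq:small}, $\int_0^1W^2\le C_1$ with $C_1$ independent of $K$. By Lemma~\ref{lem:profile},
\[ \int_0^1y(1-y)|\del_yw|^2dy\le(1+C\eps)\int|w'|^2dx_1 . \]
Multiply the inequality of Lemma~\ref{lem:KV} by $\Gamma K^{-2}$. Using Lemma~\ref{lem:dissipation} and \eqref{eq:constraint}, we get
\[ \Gamma\av{w^2}-\tfrac23\Gamma K\av{w^3}\le(1-\delta_0)\cD-\delta_0\Gamma\av{w^2}+CG+o(1)Z . \]
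Inserting this, \eqref{eq:J} and \eqref{eq:N} in the definition of $R$ gives
\[ R\le-\delta_0\cD-\delta_0\Gamma N-cKG+CG+C\sqrt{GZ}+o(1)Z+CK\av\cP . \]
The constant $\delta_0$ is independent of $K$, so \eqref{eq:core} follows for large $K$.
\end{proof}

Under (A4) nothing more is needed, and we put $I=R_I=0$. The rest of this section concerns \eqref{eq:NS}. Fix a smooth function $b\ge0$ with $b=0$ on $[0,2]$ and $b(\rho)=\rho^{2\gamma/q}$ on $[3,\infty)$. Writing $b$ for $b(\rho)$, define
\[ \Psi=\phi\,\cB b,\qquad I=\int\rho v\cdot\Psi\,dx,\qquad P=\av{\tilde p\,b}\ge c\av{\rho^{\gamma(1+2/q)}\one_{\rho\ge3}} . \]
The set $\{\rho\ge2\}$ is contained in the far set, so
\begin{equation}\label{eq:b}
\norm b_m+\norm{\rho b'}_m\le CG^{1/m}\quad(1\le m\le q/2),\qquad\norm{\rho\one_{\rho\ge2}}_m\le CG^{1/m}\quad(1\le m\le\gamma).
\end{equation}
We denote by $g_1$ any function satisfying $\norm{g_1}_m\le C_mG^{1/m}$ for $1<m\le q/2$. By Lemma~\ref{lem:bog}, each of
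\[ \Psi,\qquad\nabla\Psi,\qquad\del_\xi\Psi=-\phi\,\cB\big[(\phi'/\phi)(b-\av b)\big] \]
has the form $\phi g_1$. Since $4/q+1/\gamma\le1$, Young's inequality gives $\rho g_1^2\le2g_1^2+\rho^\gamma\one_{\rho\ge2}+|g_1|^{q/2}$. Therefore
\begin{equation}\label{eq:g1}
\av{(1+\rho)g_1^2}\le CG\le CN .
\end{equation}
Also $|\del_\xi v|\le C\eps$ and $\av\rho\le C(1+N)$. By the Cauchy--Schwarz inequality, with no restriction on the size of $N$,
\begin{equation}\label{eq:I}
|I|\le CN,\qquad|\del_\xi I|\le C(N+\eps N^{1/2}).
\end{equation}

\begin{proposition}[Control of large densities]\label{prop:virial}
For a weak solution of \eqref{eq:NS} and fixed $\xi$, the function $I$ is absolutely continuous in time. Its derivative $R_I(t,\xi)$ is continuous in $\xi$ and is bounded, locally uniformly in $\xi$, by a function in $L^1(0,T)$. At almost every time, for every $\xi$ with $N\le CK^{-2}$,
\[ R_I\ge P-C\big(G^{2/5}Z+G^{5/6}Z^{1/2}+\eps Z\big). \]
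\end{proposition}

\begin{proof}
The momentum equation and the renormalized continuity equation give
\begin{gather*}
\del_t(\rho v)+\dv(\rho v\otimes u)+\nabla\tilde p=\nu\dv(B\nabla v)-\tilde u'(\rho u_1-\tilde\rho\tilde u)e_1,\\
\del_t\Psi=-\cA\dv(\phi bu)+\phi\,\cB\big[(\phi'/\phi)bu_1-(\rho b'-b)\dv u\big].
\end{gather*}
Since $\dv\Psi=\phi(b-\av b)$, testing the first equation with $\Psi$ gives $dI/dt=R_I$, where
\begin{equation}\label{eq:RI}
R_I=P-\av{\tilde p}\av b+\int(\rho v\otimes u-\nu B\nabla v):\nabla\Psi-\int\tilde u'(\rho u_1-\tilde\rho\tilde u)\Psi_1+\int\rho v\cdot\del_t\Psi .
\end{equation}
We estimate these terms first, and justify the computation afterwards.

Insert $u=\tilde ue_1+v$ in the formula for $\del_t\Psi$. The terms with $\tilde u$ have the form $\phi g_1$. Write the terms with $v$ as $\phi g_2$. We claim that
\begin{equation}\label{eq:g2}
\norm{g_2}_m\le C\,G^{1/m-1/q}Z^{1/2}\qquad\text{for}\quad\frac3q\le\frac1m<\frac12+\frac1q .
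\end{equation}
For the terms containing $bv$, this follows from H\"older's inequality, \eqref{eq:b} and Lemma~\ref{lem:bog}. For the term containing $\dv v$, use the second inequality of Lemma~\ref{lem:bog} with $1/s=1/2+1/m-1/q$. This is allowed because $1/2-1/q\le1/d$. As $\phi\le1$, we have $\norm{\phi^{1/m}(\rho b'-b)\dv v}_{L^s}\le CG^{1/m-1/q}D^{1/2}$, and \eqref{eq:g2} follows.

Let $j\in\{1,2\}$ and $j/q+1/m\le4/q$. Splitting at $\rho=2$ and using \eqref{eq:b}, we get for any $g$
\[ \av{\rho|v|^j|g|}\le C\norm v_q^j\big(\norm g_{q/(q-j)}+G^{1-j/q-1/m}\norm g_m\big). \]
For $g_1$ take $m=q/2$. For $g_2$ take $j=1$ and $m=q/3$, and bound $\norm{g_2}_{q/(q-1)}$ by the case $1/m=2/5+1/q$ of \eqref{eq:g2}. Since $q\geq6$ and $G\le1$,
\[ \av{\rho|v||g_1|}\le CG^{5/6}Z^{1/2},\qquad\av{\rho|v|^2|g_1|}\le CG^{2/3}Z,\qquad\av{\rho|v||g_2|}\le CG^{2/5}Z . \]
These bounds control the convective term and the last term of \eqref{eq:RI}. Next, $|\av{\tilde p}\av b|\le CN^{1/2}G$. Finally $|\rho u_1-\tilde\rho\tilde u|\le C(1+\rho)^{1/2}\E^{1/2}$, so by \eqref{eq:g1} the terms containing $\nu$ and $\tilde u'$ are at most $C\eps Z$. This proves the lower bound.

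Without smallness of $N$, the same inequalities bound $|R_I-P|$ by a constant depending on $N$ times $1+\norm v_{H^1}^2$. Moreover $P\in L^1(0,T)$ by \eqref{eq:lions}. This gives the integrable majorant, and continuity in $\xi$ follows from Lemma~\ref{lem:bog} and dominated convergence. To justify \eqref{eq:RI}, first replace $b$ by a bounded truncation, and mollify and cut off $\Psi$ to obtain a test function. The bounds just proved allow us to remove the mollification, the cutoff and the truncation in turn. Since $\rho u$ and $b(\rho)$ are weakly continuous in time and $\cB$ gains one derivative, $I$ is continuous up to $t=0$.
\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

In both settings we define
\[ \F=\int a\E\,dx-\eps K^{3/4}I,\qquad\cR=R-K^{3/4}R_I . \]
The coefficient $K^{3/4}$ is large enough for $P$ to absorb $\cP$, and small enough for the errors in $R_I$ to be harmless.

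\begin{proof}[Proof of Theorem~\ref{thm:technical}]
By \eqref{eq:I}, $|\F-E|\le CK\eps E$. Suppose $\del_\xi\F=0$. Then $Y=K^{3/4}\del_\xi I$, so Proposition~\ref{prop:core} applies by \eqref{eq:I}. In particular $G\le CN\le CK^{-2}$. For \eqref{eq:NS}, H\"older's inequality gives
\begin{equation}\label{eq:P}
\av\cP\le CP^{1/2}\norm v_q\av{\rho^\gamma\one_{\rho\ge3}}^{1/2-1/q}\le CK^{-2/3}\sqrt{PZ}.
\end{equation}
Hence $CK\av\cP\le K^{3/4}P+CK^{-1/12}Z$. Propositions~\ref{prop:core} and~\ref{prop:virial} now yield
\[ \cR\le-cZ-cKG+C\big(K^{-1/12}+K^{-1/20}+K^{3/4}\eps\big)Z+CK^{1/12}\sqrt{GZ}. \]
We fix $K$ large, and then $\eps_0$ so small that \eqref{eq:regime} holds. In both settings we conclude that
\begin{equation}\label{eq:critical}
\cR\le-cZ\qquad\text{whenever }\del_\xi\F=0 .
\end{equation}

For use in Section~\ref{sec:existence}, we will apply \eqref{eq:time} only on a subset $\mathcal O$ of the $(t,\xi)$ half-plane. Under (A4), $\mathcal O$ is everything. For \eqref{eq:NS} we put
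\[ \mathcal O=\{(t,\xi):\av{\min(\rho(t),1)}>1/2\}. \]
The function in this definition is continuous in $(t,\xi)$. It is at least $3/4$ at critical points of $\F$, because $h$ is small and $\av\far\le CK^{-2}$ there.

By Propositions~\ref{prop:time} and~\ref{prop:virial} there is a set $\mathcal T\ni0$ of full measure such that
\begin{equation}\label{eq:integrated}
\F(t',\xi)\le\F(t,\xi)+\eps\int_t^{t'}\cR(\tau,\xi)\,d\tau
\end{equation}
whenever $t<t'$ lie in $\mathcal T$ and $[t,t']\times\{\xi\}\subset\mathcal O$. Indeed, we take common Lebesgue points for rational $\xi$ and extend by continuity. This is possible because $\cR$ is continuous in $\xi$, with a locally uniform integrable majorant.

Fix $T$. By \eqref{eq:triangle}, $E(t,\xi)\to\infty$ as $|\xi|\to\infty$, uniformly for $t\in\mathcal T\cap[0,T]$. The minimizers of $\F(t,\cdot)$ therefore exist and lie in a fixed compact interval $\mathcal I$. Let $\xi(t)$ be the least minimizer, which is measurable. By uniform continuity there is $\tau_0>0$ such that $[t,t']\times\{\xi(t)\}\subset\mathcal O$ whenever $t\in\mathcal T$ and $t<t'\le\min(t+\tau_0,T)$. For such $t'\in\mathcal T$, \eqref{eq:integrated} gives
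\begin{equation}\label{eq:envelope}
\cM(t')-\cM(t)\le\eps\int_t^{t'}\cR(\tau,\xi(t))\,d\tau .
\end{equation}
Thus $\cM(t)-\eps\int_0^t\sup_{\mathcal I}|\cR|$ is non-increasing on $\mathcal T\cap[0,T]$. It follows that $\cM$ is differentiable almost everywhere and that $\cM(t_2)-\cM(t_1)\le\int_{t_1}^{t_2}\cM'$. Almost every $t$ is a Lebesgue point of $\tau\mapsto\cR(\tau,\cdot)\in C(\mathcal I)$. At such points \eqref{eq:envelope} and \eqref{eq:critical} give
\[ \cM'(t)\le\eps\cR(t,\xi(t))\le-c\eps Z . \]
Since $\eps Z$ is comparable to $\int\nu|\nabla v|^2+|S'|\E\,dx$, the theorem is proved.
\end{proof}

It remains to bound the shift and to make it Lipschitz.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We keep the rescaled variables, and redefine $\xi(t)=0$ for $t\le0$. By Theorem~\ref{thm:technical}, $E(t,\xi(t))\le2E_0$ on $\mathcal T$ and $\eps\int D\,dt\le CE_0$.

Let $t_1<t_2$ lie in $\mathcal T$. Put $\xi_i=\xi(t_i)$ and $M=1+t_2-t_1+|\xi_2-\xi_1|$. Test \eqref{eq:main} on $(t_1,t_2)$ with $l\psi$, where $\psi(x_1)\in[0,1]$ equals $1$ for $|x_1-\xi_1|\le2M$, vanishes for $|x_1-\xi_1|\ge3M$, and satisfies $|\psi'|\le C/M$. All translates of $S$ have the same constant total flux $f_\sigma(U_-)$. By \eqref{eq:elementary}, the total flux of $U$ differs from it by at most $C(\E^{1/2}+\E+\eps|\nabla v|)$, evaluated with the shift $\xi(t)$. Hence
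\[ \Big|\int\psi\,l\cdot(U(t_2)-U(t_1))\Big|+\sum_{i=1}^2\int\psi\,|U(t_i)-S(\cdot-\xi_i)|\le C\big(\sqrt{ME_0}+E_0\big). \]
On the other hand $l\cdot S'=-2\eps\phi$, so $|\int\psi\,l\cdot(S(\cdot-\xi_2)-S(\cdot-\xi_1))|\ge c\eps|\xi_2-\xi_1|$. By Young's inequality,
\begin{equation}\label{eq:shift}
|\xi_2-\xi_1|\le C\big(\eps^{-1}\sqrt{(1+t_2-t_1)E_0}+\eps^{-2}E_0\big).
\end{equation}

Define $X(t)=\int_{t-1}^t\xi(\tau)\,d\tau$ and $\varkappa=\eps^{-1}\sqrt{E_0}+\eps^{-2}E_0$. By \eqref{eq:shift}, $|X'|+|X-\xi|\le C\varkappa$ almost everywhere. Therefore
\[ \int|S(x_1-X)-S(x_1-\xi)|^2dx\le C\eps^2\min(\varkappa,\varkappa^2)\le CE_0, \]
and \eqref{eq:triangle} gives $E(t,X(t))\le CE_0$. The bound on $|X|$ is \eqref{eq:shift} with $t_1=0$, after undoing the dilation.
\end{proof}

\section{Existence of weak solutions}\label{sec:existence}

Section~\ref{sec:proof} used the entropy inequality only through \eqref{eq:time} on $\mathcal O$. To prove Theorem~\ref{thm:existence} it is therefore enough to construct a global weak solution with that property. The restriction to $\mathcal O$ matters, because approximate velocities are not known to converge strongly in a vacuum.

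We use the approximation scheme and the compactness theory of \cite{Li,FNP,Fe}, valid for $\gamma>d/2$. From them we import the following facts. At each stage of the scheme, bounds on the energy and the dissipation, together with higher integrability of the pressure, yield a subsequence such that, locally in space,
\begin{equation}\label{eq:compact}
\begin{gathered}
\rho_j\to\rho\ \text{ a.e.\ and in }C_{weak}([0,T];L^\gamma),\qquad u_j\rightharpoonup u\ \text{ in }L^2H^1,\\
\rho_ju_j\to\rho u\ \text{ in }C_{weak}([0,T];L^{2\gamma/(\gamma+1)}).
\end{gathered}
\end{equation}
The limit solves the limiting equations. Once the artificial diffusion is removed, it is renormalized and $\rho\in C([0,T];L^1_{loc})$. We add two terms to the scheme, check that they do not affect these facts, and follow the energy flux through the limits.

Since $H^1$ embeds compactly in $L^{2\gamma/(\gamma-1)}$ on bounded sets, \eqref{eq:compact} implies
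\begin{equation}\label{eq:strong}
(\rho_j+\rho)|u_j-u|^2\to0\quad\text{in }L^1_{loc}.
\end{equation}
In particular the energy density and its convective flux converge locally in measure. They converge in $L^1_{loc}$ as soon as they are equi-integrable.

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
\emph{Step 1: approximation.} Fix $\Theta\ge\max(\gamma,12)$ and an even integer $s>\Theta+1$. Let $p_\delta=p+\delta\rho^\Theta$, let $H_\delta$ be the corresponding potential, and put $e_\delta=\frac12\rho|u|^2+H_\delta(\rho)$. Write $\mathbb Su=\nu B\nabla u$. On the torus obtained by giving $x_1$ the period $2/\delta$, consider
\begin{gather*}
\del_t\rho+\dv(\rho u)=\kappa\Delta\rho,\\
\del_t(\rho u)+\dv(\rho u\otimes u)+\nabla p_\delta+\kappa\nabla\rho\cdot\nabla u=\dv\mathbb Su-\delta|u|^{s-2}u-\tau\Delta^4u .
\end{gather*}
The last two terms are the additions. The use of a higher order viscosity to retain a local energy balance goes back to Beir\~ao da Veiga \cite{BdV}.

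Modify $(\tilde\rho,\tilde u)$ within distance $1$ of $x_1=\pm1/\delta$ so that it becomes periodic, with uniformly bounded derivatives and with $\tilde\rho\tilde u$ still constant. Take smooth data of positive density whose energy relative to this pair is bounded, and whose density, momentum and energy converge in $L^1_{loc}$ to those of $U_0$ as $\delta\to0$.

For the Galerkin approximations, the energy estimate bounds $u$ in $L^2H^4\subset L^2W^{1,\infty}$. So $\rho$ is bounded above, away from zero, and in $L^\infty H^1\cap L^2H^2$. Testing with $\del_tu$ and applying Gronwall's inequality bounds $\del_tu$ in $L^2L^2$ and $u$ in $L^\infty H^4$. We obtain a global strong solution. It satisfies
\begin{multline}\label{eq:local}
\del_te_\delta+\dv((e_\delta+p_\delta)u)-u\cdot\dv\mathbb Su+\delta|u|^s+\kappa H_\delta''|\nabla\rho|^2\\
=\kappa\Delta H_\delta(\rho)-\tfrac\kappa2\dv(|u|^2\nabla\rho)-\tau u\cdot\Delta^4u .
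\end{multline}

\emph{Step 2: $\tau\to0$, then $\kappa\to0$.} Test \eqref{eq:local} with $\chi\ge0$. After moving the derivatives off $\rho$, the first two terms on the right are $O(\kappa)$ by the energy estimate. The third is at most $C_\chi\tau\norm u_{L^2H^4}\norm u_{L^2H^3}$. This tends to zero, by interpolation between the bounds on $\tau^{1/2}\norm u_{L^2H^4}$ and $\norm u_{L^2H^1}$.

The limit $\tau\to0$ is the usual Galerkin limit, since $\tau\Delta^4u\to0$ in $L^2H^{-4}$. The force $\delta|u|^{s-2}u$ is bounded in $L^{s/(s-1)}$. We call its weak limit $\mathfrak f_\delta$, and we do not need to identify it. In the pressure estimate and the effective flux identity as $\kappa\to0$, it is paired only with the inverse divergence of the density, which converges uniformly because $\Theta>d$. So \eqref{eq:compact} holds at both stages, with the usual bound for $\rho$ in $L^{\Theta+1}_{t,x}$. As $u$ is bounded in $L^s_{t,x}$ with $s>\Theta+1$, both $e_\delta$ and $(e_\delta+p_\delta)u$ are equi-integrable and converge in $L^1$.

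Next compute the derivative of the unweighted relative energy $E_\delta$, as in Proposition~\ref{prop:time}. The terms containing $\kappa$ and $\tau$ either have a good sign or vanish in the limits above. The damping contributes at most $-\frac\delta2\int|u|^s+C$, because the torus has volume $2/\delta$. The other terms are bounded by $C(1+E_\delta)$ plus half the dissipation. For $\tau\ll\kappa\ll\delta$, Gronwall's inequality gives
\begin{equation}\label{eq:uniform}
\sup_{[0,T]}E_\delta+\int_0^T\norm v_{H^1}^2\,dt+\delta\int_0^T\!\!\int|u|^s\le C_T,
\end{equation}
uniformly in $\delta$. To bound $\norm v_{L^2}$ we used $|\{\rho<1/2\}|\le CE_\delta$ and Poincar\'e's inequality on slabs of length comparable to $1+E_\delta$. In particular $\mathfrak f_\delta\to0$ in $L^{s/(s-1)}$ as $\delta\to0$.

\emph{Step 3: $\delta\to0$.} Extend the solutions periodically to $\Omega$. Choose $\vartheta>2/q$ with
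\[ \vartheta<\tfrac12,\qquad\vartheta+\tfrac2q+\tfrac1\gamma\le1,\qquad\vartheta\le\tfrac1d+\tfrac1s . \]
Test the momentum equation with $\phi\cB b$, for any translate of $\phi$, where now $b$ is a truncation of $(1+p_\delta)^\vartheta$. By \eqref{eq:uniform}, $\norm b_{1/\vartheta}$ and $\norm{\rho b'}_{1/\vartheta}$ are bounded. Lemma~\ref{lem:bog} bounds $\cB b$ and $\nabla\cB b$ in $\norm\cdot_{1/\vartheta}$, and $\cB b$ in $\norm\cdot_s$, uniformly in time. As in \eqref{eq:g2}, it also bounds $\norm{\del_t\cB b}_m$ in $L^2(0,T)$ for $1/m=\vartheta+1/q$. By H\"older's inequality all terms other than $\int\av{p_\delta b}\,dt$ are bounded, including the one with $\mathfrak f_\delta$. Hence
\begin{equation}\label{eq:pressure}
\sup_k\int_0^T\!\!\int_{|x_1-k|<1}p_\delta^{1+\vartheta}\le C_T .
\end{equation}

The compactness theory now gives \eqref{eq:compact} and a weak solution on $\Omega$ satisfying \eqref{eq:lions}. Its only nonlocal step is to integrate the inequality $\del_t\mathfrak d+\dv(\mathfrak du)\le0$, where $\mathfrak d\ge0$ is the defect in the weak convergence of $\rho\log\rho$ and $\mathfrak d(0)=0$. By \eqref{eq:uniform}, $\mathfrak d\in L^\infty(L^1\cap L^{q/(q-1)})$. So $\mathfrak du$ is integrable, and the integration over $\Omega$ is legitimate.

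On a bounded set, H\"older's inequality gives
\begin{align*}
\iint p_\delta|u|\one_{p_\delta>M}&\le C\norm u_{L^2L^q}\Big(\iint p_\delta^{1+2/q}\one_{p_\delta>M}\Big)^{1/2},\\
\iint\rho|u|^3\one_{\rho>M}&\le C\norm u_{L^2L^q}^2\norm{\rho\one_{\rho>M}}_{L^\infty L^{q/(q-4)}}^{1/2}.
\end{align*}
Both tend to zero as $M\to\infty$, uniformly in $\delta$, by \eqref{eq:pressure} and because $q/(q-4)<\gamma$. On the complementary sets we use the $L^2$ bound for $u$ and the inequality $\rho|u|^{10/3}\le M^{1/3}(\rho|u|^2)^{2/3}|u|^2$, whose right side is bounded in $L^1$. Thus $e_\delta$ and $(e_\delta+p_\delta)u$ are equi-integrable, and converge in $L^1_{loc}$.

For the limit solution, \eqref{eq:lions} and the unweighted form of \eqref{eq:P} give $\int_0^T\!\int_{|x_1|<M}\cP=O(M^{1/2})$. By \eqref{eq:NSflux}, the same bound holds for $|J|$.

\emph{Step 4: the viscous flux.} Choose a diagonal sequence $(\rho_j,u_j)$ of the strong solutions of Step 1 along which all the above bounds and convergences hold. Put $\hat u_j=u_j-u$. Passing to the limit in \eqref{eq:local}, we find that the left side of \eqref{eq:entropy} is at least
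\[ \liminf_{j\to\infty}\iint\mathbb S\hat u_j:\nabla(\chi\hat u_j). \]
Fix $\xi$ and take $\chi=\omega(t)\,a\,\psi(x_1/M)^2$, where $\omega\ge0$ and $\operatorname{supp}\omega\times\{\xi\}\subset\mathcal O$. Let $z_j=\psi(x_1/M)\hat u_j$. By \eqref{eq:uniform}, the last integral equals $\int\omega\int\mathbb Sz_j:\nabla(az_j)+O(1/M)$ for large $j$. We have $|a'|=K\eps\phi$ with $K\eps$ small. On $\mathcal O$, Lemma~\ref{lem:sobolev} applies with the weight $\min(\rho,1)$. Therefore
\[ \int\mathbb Sz_j:\nabla(az_j)\ge\nu\Big(\frac\mu2\norm{\nabla z_j}_{L^2}^2-CK\eps\norm{z_j}_2\norm{\nabla z_j}_{L^2}\Big)\ge-C\av{\rho|z_j|^2}. \]
By \eqref{eq:strong}, the right side tends to zero in $L^1(0,T)$. Hence \eqref{eq:entropy} holds for this $\chi$ up to an error $O(1/M)$. The proof of Proposition~\ref{prop:time} then gives \eqref{eq:time} on $\mathcal O$, as required.
\end{proof}

\begin{thebibliography}{CCVW}

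\bibitem[BdV]{BdV} H. Beir\~ao da Veiga, \emph{On the construction of suitable weak solutions to the Navier--Stokes equations via a general approximation theorem}, J. Math. Pures Appl. 64 (1985).

\bibitem[BC]{BC} P. Blochas and J. Cheng, \emph{Viscous destabilization for large shocks of conservation laws}, arXiv:2501.01537.

\bibitem[CCVW]{CCVW} G. Chen, J. Cheng, A. Vasseur and Y. Wang, \emph{Uniqueness and stability of planar shock wave to 2D compressible Euler equations in the vanishing viscosity limit of compressible Navier--Stokes equations}, arXiv:2610.10341.

\bibitem[CKKV]{CKKV} K. Choi, M.-J. Kang, Y.-S. Kwon and A. Vasseur, \emph{Contraction for large perturbations of traveling waves in a hyperbolic-parabolic system arising from a chemotaxis model}, Math. Models Methods Appl. Sci. 30 (2020).

\bibitem[Da]{Da} C. Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Rational Mech. Anal. 70 (1979).

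\bibitem[Di]{Di} R. DiPerna, \emph{Uniqueness of solutions to hyperbolic conservation laws}, Indiana Univ. Math. J. 28 (1979).

\bibitem[EKK]{EKK} N. Eun, M.-J. Kang and J. Kim, \emph{Contraction of viscous-dispersive shocks: zero viscosity-capillarity limits}, arXiv:2602.13788.

\bibitem[FZZ]{FZZ} D. Fang, R. Zi and T. Zhang, \emph{Decay estimates for isentropic compressible Navier--Stokes equations in bounded domain}, J. Math. Anal. Appl. 386 (2012).

\bibitem[Fe]{Fe} E. Feireisl, \emph{Dynamics of Viscous Compressible Fluids}, Oxford University Press, 2004.

\bibitem[FNP]{FNP} E. Feireisl, A. Novotn\'y and H. Petzeltov\'a, \emph{On the existence of globally defined weak solutions to the Navier--Stokes equations}, J. Math. Fluid Mech. 3 (2001).

\bibitem[Ka]{Ka} M.-J. Kang, \emph{$L^2$-type contraction for shocks of scalar viscous conservation laws with strictly convex flux}, J. Math. Pures Appl. 145 (2021).

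\bibitem[KO]{KO} M.-J. Kang and H. Oh, \emph{Decay of large solutions around shocks to multi-D viscous conservation law with strictly convex flux}, arXiv:2501.04311.

\bibitem[KV1]{KV1} M.-J. Kang and A. Vasseur, \emph{Criteria on contractions for entropic discontinuities of systems of conservation laws}, Arch. Ration. Mech. Anal. 222 (2016).

\bibitem[KV2]{KV2} M.-J. Kang and A. Vasseur, \emph{Contraction property for large perturbations of shocks of the barotropic Navier--Stokes system}, J. Eur. Math. Soc. 23 (2021).

\bibitem[KV3]{KV3} M.-J. Kang and A. Vasseur, \emph{Uniqueness and stability of entropy shocks to the isentropic Euler system in a class of inviscid limits from a large family of Navier--Stokes systems}, Invent. Math. 224 (2021).

\bibitem[KVW]{KVW} M.-J. Kang, A. Vasseur and Y. Wang, \emph{$L^2$-contraction of large planar shock waves for multi-dimensional scalar viscous conservation laws}, J. Differential Equations 267 (2019).

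\bibitem[KMV]{KMV} Y.-S. Kwon, J. Meng and A. Vasseur, \emph{$a$-contraction applied to the time-asymptotic stability of weak shocks for a general 1-D viscous system}, arXiv:2611.01258.

\bibitem[Li]{Li} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol.~2: Compressible Models}, Oxford University Press, 1998.

\bibitem[MP]{MP} A. Majda and R. Pego, \emph{Stable viscosity matrices for systems of conservation laws}, J. Differential Equations 56 (1985).

\bibitem[Pe]{Pe} R. Pego, \emph{Stable viscosities and shock profiles for systems of conservation laws}, Trans. Amer. Math. Soc. 282 (1984).

\bibitem[St]{St} L. Stokols, \emph{$L^2$-type contraction of viscous shocks for large family of scalar conservation laws}, arXiv preprint, November 2019.

\bibitem[WW]{WW} T. Wang and Y. Wang, \emph{Nonlinear stability of planar viscous shock wave to three-dimensional compressible Navier--Stokes equations}, arXiv:2204.09428.

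\end{thebibliography}

\end{document}
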